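\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\tO}{\tilde{O}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\poly}{poly}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Gomory--Hu Trees in Directed Graphs via Low-Rank Peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We give a randomized algorithm that computes the Gomory--Hu tree of an $m$-edge directed graph, with values truncated at $k$, in $m^{1+o(1)}$ time for every $k=m^{o(1)}$. In particular, it finds the $k$-edge-connected components. Under SETH, this range of $k$ is the largest possible for capacitated graphs. For unit capacities we obtain the entire tree, and hence the components for all $k$ at once, in $O(m^{2-c})$ time for a constant $c>0$. Subquadratic algorithms were known only for $k\le 3$, or for graphs that are already $(k-2)$-edge-connected.
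\end{abstract}

\section{Introduction}

Let $\lambda(u,v)$ be the value of a minimum $u$--$v$ cut in a directed graph, and let $\bar\lambda(u,v)=\min\{\lambda(u,v),\lambda(v,u)\}$. This is the least capacity whose removal places $u$ and $v$ in different strongly connected components (SCCs). For each $k$, the relation $\bar\lambda(u,v)\ge k$ is an equivalence, and its classes are the \emph{$k$-edge-connected components}. Schnorr~\cite{Schnorr79} showed that all these values fit in one weighted tree on the vertex set: $\bar\lambda(u,v)$ is the least weight on the tree path between $u$ and $v$. We call it the \emph{directed Gomory--Hu tree}. It records values only, since trees that also display the cuts need not exist~\cite{Benczur95}. A \emph{$k$-partial} tree records $\min\{k,\bar\lambda(u,v)\}$.

The lightest edge of the tree is the global mincut. Cen, Li, Nanongkai, Panigrahi and Saranurak~\cite{CLNPS21} found this one value with $\tO(\sqrt n)$ maxflows, and Fleischmann, Li, Saranurak and Wang~\cite{FLSW26} recently found it in almost-linear time. In undirected graphs, the same line of research went on from the global mincut to the whole tree~\cite{ALPS23}. In directed graphs, the rest of the tree has remained at about $n$ maxflows, even if one asks only for the $4$-edge-connected components. We show that every value of subpolynomial size can be found in almost-linear total time.

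\begin{theorem}\label{thm:main}
There is a Monte Carlo algorithm that, given an $m$-edge directed graph with positive integer capacities and an integer $2\le k\le m$, computes a $k$-partial Gomory--Hu tree whp in time
\[
m^{1+o(1)}\cdot 2^{O(\log^{3/4}m\,\cdot\,\log^{1/4}k)}.
\]
This is $m^{1+o(1)}$ for $k=m^{o(1)}$, and $m^{1+O(\gamma^{1/4})+o(1)}$ for $k=m^\gamma$.
\end{theorem}

Because the bound remains useful for polynomially large $k$, it gives a truly subquadratic algorithm for the entire tree.

\begin{theorem}\label{thm:full}
There is a constant $c>0$ such that the Gomory--Hu tree of an $m$-edge directed multigraph with unit capacities can be computed whp in $O(m^{2-c})$ time.
\end{theorem}

A short adaptation of a reduction of Krauthgamer and Trabelsi~\cite{KT18} shows that Theorem~\ref{thm:main} reaches almost-linear time in exactly the range where this is possible.

\begin{theorem}\label{thm:lower}
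Assume the randomized Strong Exponential Time Hypothesis (SETH), and let $0<\delta<\gamma\le 1$. No algorithm finds the $k$-edge-connected components of capacitated directed graphs for all $k\le m^\gamma$ in $O(m^{1+\gamma-\delta})$ time.
\end{theorem}

\paragraph{Our Techniques.}
Undirected Gomory--Hu algorithms find many disjoint small cuts and recurse inside each one, after contracting its outside. Both halves of this plan fail in a digraph. The small cuts overlap, possibly in most of the graph. Contraction also changes connectivity, because a set with few entering edges can have many leaving edges. Our approach has three ingredients.
\begin{itemize}
\item \emph{Connectivity as rank.} A random linear network code turns connectivities into ranks of blocks of an inverse matrix~\cite{CLL13}, but multiplying by this inverse is slow when the graph has cycles. We pass to a \emph{lift} of the graph in which all cycles run through a few hubs at each scale. The lift multiplies all cut values by the same factor, up to a tiny error, and its linear systems can be solved quickly. It refines the DAG projections of Haeupler, Jiang and Saranurak~\cite{HJS26}, from which we take the copying of the graph and the treatment of clusters by size. Stars on expander clusters also appear in~\cite{BBLST25}.

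\item \emph{Peeling instead of contraction.} Inside overlapping small cuts we find almost disjoint pieces that have only $O(k)$ edges into the rest of their own cut. From inside such a piece, the remainder of the graph acts as a low-rank linear map. We learn these maps for all pieces together, by sending test signals from all of them at once. The signals interfere, but the interference at a piece must cross its small cut, so it changes almost no rank. A similar superposition is used to reconstruct hierarchical matrices~\cite{LLY11}.

\item \emph{A shallow recursion.} Each peeling step duplicates vertices $\poly(k,\log m)$ times, so it must shrink the instances by a much larger factor. As in~\cite{CLNPS21}, we separate balanced from unbalanced cuts. We cannot always find a balanced cut of value less than $k$ when one exists. Instead we look only at cuts of the current minimum value. Either one of them is balanced and we split along it, or they make all relevant cuts unbalanced and peeling applies. The groups to be peeled come from bitwise tests in the style of isolating cuts~\cite{LP20,AKT21}.
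\end{itemize}

We have not optimized the exponents. The constant $c$ is small, so Theorem~\ref{thm:full} improves on $n$ maxflows only for sparse graphs. A bound of the form $m^{1+o(1)}\poly(k)$ remains open, as does a deterministic algorithm.

\paragraph{Previous Work.}
Schnorr~\cite{Schnorr79} built the tree with $O(n\log n)$ maxflows, and Nagamochi and Watanabe~\cite{NW93} found the components for one value of $k$ with $O(n)$ maxflows. Linear-time algorithms are known for $k=1$~\cite{Tarjan72}, for $k=2$~\cite{GILP15} and, with randomization, for $k=3$~\cite{GIK24}. To our knowledge, no subquadratic bound was known for general digraphs and any $k\ge4$. In undirected graphs, partial trees were computed in $\tO(m\poly(k))$ time by Hariharan, Kavitha and Panigrahi~\cite{HKP07}, who also raise the connectivity one unit at a time.

\paragraph{Recent Work.}
The closest result is that of Georgiadis, Kipouridis, Kosinas, Papadopoulos and Parotsidis~\cite{GKKPP26}. They compute the $(k+2)$-edge-connected components in subquadratic time when the digraph is $k$-edge-connected. Our theorems need no such assumption. The values $\min\{k,\lambda(s,v)\}$ from a single source $s$ are a special case of our problem, obtained by adding an edge of capacity $k$ from every vertex to $s$. For that case, \cite{CLL13} is exact on DAGs, and~\cite{HJS26} gives an $n^{o(1)}$-approximation on general digraphs in $k^\omega m^{1+o(1)}$ time.

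\section{The Directed Gomory--Hu Algorithm}\label{sec:alg}

We fix $k$ and compute the $k$-edge-connected components, which we call \emph{components} for short. Replace each edge of capacity $c$ by $\min\{c,k\}$ parallel edges, and delete loops and isolated vertices. From now on $G=(V,E)$ is this multigraph, with $n$ vertices and $m$ edges. The extra factor of $k$ in its size is absorbed by the bound in Theorem~\ref{thm:main}.

For $Y\subseteq V$, let $\rho(Y)$ be the number of edges entering $Y$, and let $\vol(Y)$ be the sum of the degrees in $Y$. Let $\lambda(A,B)=\min\{\rho(Y):B\subseteq Y\subseteq V\setminus A\}$, which is $\infty$ if $A\cap B\neq\emptyset$. Since $\rho$ is submodular, the sets attaining this minimum are closed under union and intersection. A cut \emph{separates} two vertices if it contains exactly one of them. Two vertices are in the same component if and only if no cut with $\rho(Y)<k$ separates them.

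\begin{definition}
An \emph{instance} is a triple $(P,\Sigma,\Theta)$ of subsets of $V$: a piece, a set of sources, and a set of sinks. A cut $Y\subseteq V$ is \emph{admissible} if $\Theta\subseteq Y\subseteq V\setminus\Sigma$ and $\rho(Y)<k$. For $A,B\subseteq P$, let
\[
\mu(A,B)=\min\{k,\ \lambda(\Sigma\cup A,\Theta\cup B)\}.
\]
If $\mu(A,B)<k$, a cut attaining this value is a \emph{mincut for $(A,B)$}.
\end{definition}

Cuts are always subsets of the whole graph, although an instance will be handled in time proportional to the volume of its piece. To \emph{reverse} an instance, we reverse all edges, exchange $\Sigma$ with $\Theta$, and complement all cuts. This exchanges the two arguments of $\mu$.

The algorithm sees an instance only through the following data structure, which we construct in Sections~\ref{sec:lift}--\ref{sec:models}.

\begin{lemma}\label{lem:model}
Let $d=O(\log m)$ and $\sigma\le\poly(m)$ be positive integers. For some
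\[
\Delta=2^{O\left(\sqrt{\log m\,\cdot\,(d+\log(\sigma k\log m))}\right)}
\]
there is a data structure for instances, called a \emph{model}, such that a model of $(V,\emptyset,\emptyset)$ can be built in $m^{1+o(1)}\Delta$ time. Given a model of $(P,\Sigma,\Theta)$, each of the following operations takes $\vol(P)\Delta$ time, on the instance or on its reverse.
\begin{description}
\item[Query.] Fix $A,B\subseteq P$. Afterwards, $\mu(A,B\cup B')$ is returned in $\Delta$ time for any $B'\subseteq P$ with $|B'|\le2$.
\item[Split.] Given $P\cap X$ for an admissible cut $X$, build models of $(P\cap X,\Sigma,\Theta)$ and $(P\setminus X,\Sigma,\Theta)$.
\item[Peel.] The input consists of $R\subseteq P$ with $|R|\le\sigma$, an integer $j<k$, nonempty sets $U_1,\dots,U_p\subseteq P$, and admissible cuts $X_1,\dots,X_p$ that avoid $R$. Whether a vertex of $P$ is in $X_i$ must be decidable with $O(\log n)$ queries. For all $i$ we require
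\[
\rho(X_i)=j,\qquad U_i\subseteq X_i,\qquad U_i\cap X_{i'}=\emptyset\ \ (i'\ne i),\qquad \mu(R,v)=j\ \ (v\in U_i).
\]
The output consists of sets $Q_i$ with $U_i\subseteq Q_i\subseteq P\cap X_i$, and models of the instances $(Q_i,\Sigma\cup R,\Theta)$. Each vertex is in $O(\log n)$ of the sets $Q_i$.
\end{description}
Whp, all answers are correct in any sequence of $\poly(m)$ operations chosen on the basis of earlier answers, provided that every model descends from the first by at most $d$ peels and $d\sigma$ splits.
\end{lemma}

We use the following parameters, where $C$ is a large constant:
\[
g=Ck\log m,\qquad \ell=\lceil C\log m\rceil,\qquad \sigma=\left\lceil\max\left\{9g^4,\ 2^{\sqrt{\log g\,\log m}}\right\}\right\rceil,\qquad d=\left\lceil\frac{2\log n}{\log\sigma}\right\rceil.
\]
Each recursive call has a set $U\subseteq P$ of \emph{terminals}. A \emph{$t$-sample} contains each terminal independently with probability $1/(2t)$. For $t\ge1$, it misses any fixed set of at most $t$ terminals with probability at least $1/2$.

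\begin{definition}
Fix $R\subseteq U$ and $j'<k$. A terminal $v$ is \emph{eligible} if $\mu(R,v)=j'$, and then $X(v)$ denotes the smallest mincut for $(R,v)$. Given a set $Z$ of eligible terminals, called \emph{pivots}, the \emph{group} of $z\in Z$ is the set of eligible $v$ with $X(v)\cap Z=\{z\}$.
\end{definition}

The algorithm maintains a partition $\Pi$ of $V$, initially $\{V\}$. Whenever it forms a new terminal set, it refines $\Pi$ by that set. It starts with the call $\textsc{Solve}(V,V,\emptyset,\emptyset)$ and finally outputs $\Pi$.

\paragraph{Procedure $\textsc{Solve}(P,U,\Sigma,\Theta)$.}
If $|U|\le\sigma$, refine $\Pi$ by $\{v\in U:\mu(u,v)=\mu(v,u)=k\}$ for each $u\in U$, and return. Otherwise set $\tau=|U|/\sigma$, which stays fixed during this call, and put $(P,U)$ on a work list. Process each pair $(P,U)$ on the list by the steps below. To \emph{split along} a cut $X$ means to replace the pair by $(P\cap X,U\cap X)$ and $(P\setminus X,U\setminus X)$, and to skip its remaining steps.
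\begin{enumerate}
\item If $|U|\le3g^2\tau$, call $\textsc{Solve}(P,U,\Sigma,\Theta)$ and drop the pair. Otherwise let $j=\min_{u,v\in U}\mu(u,v)$, and drop the pair if $j=k$.
\item Draw $\ell$ independent $\tau$-samples. Let $W$ be the set of terminals $v$ such that $\mu(R,v)\le j$ or $\mu(v,R)\le j$ for one of these samples $R$. If $\mu(u,v)=j$ for some $u,v\in U\setminus W$, split along the largest mincut for $(u,v)$.
\item Do the following $\ell$ times on the instance and $\ell$ times on its reverse. Draw a $g\tau$-sample $R$. For each $j'<k$ and each $i=0,\dots,\lceil\log_2 n\rceil$, make each eligible terminal a pivot with probability $2^{-i}$, and form the family of groups. If any group has more than $\tau$ terminals, split along the cut given by Lemma~\ref{lem:groups}(c).
\item Peel each family of nonempty groups from Step 3, with its sample $R$, its value $j'$ and the cuts of Lemma~\ref{lem:groups}(b). Call \textsc{Solve} on each resulting instance, with its group as the terminal set. Then replace $(P,U)$ by $(P,U\setminus W)$.
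\end{enumerate}

We state three lemmas, deduce Theorem~\ref{thm:main} from them, and then prove them.

\begin{lemma}\label{lem:sample}
Let $R$ be a $t$-sample with $t\ge1$. Whp, for every terminal $v$ with $\mu(R,v)<k$, the smallest mincut for $(R,v)$ contains at most $gt$ terminals.
\end{lemma}

\begin{lemma}\label{lem:groups}
Fix $R$, $j'$ and the pivots.
\begin{enumerate}
\item[(a)] The group of a terminal $v$, if any, is determined by $O(\log n)$ values $\mu(A,v)$, for sets $A$ that do not depend on $v$.
\item[(b)] There are cuts $X_z$ that, together with the nonempty groups, meet the requirements of Peel with value $j'$.
\item[(c)] Suppose that $|U|>3g^2\tau$, that every $X(v)$ has at most $g^2\tau$ terminals, and that some group has more than $\tau$ terminals. Then $O(\log n)$ Query operations find $P\cap X$ for an admissible cut $X$ with more than $\tau$ terminals on each side.
\end{enumerate}
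\end{lemma}

\begin{lemma}\label{lem:witness}
Whp, the following holds in Step 2. If an admissible cut separates $u,v\in W$, then so does an admissible cut with at most $g\tau$ terminals on one of its sides.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{No component is ever divided.} If $u$ and $v$ are in the same component, then $\mu(A,u)=\mu(A,v)$ and $\mu(u,A)=\mu(v,A)$ for every instance and every $A$. Each set that refines $\Pi$ is cut out of a terminal set by such values, or by an admissible cut. By induction, all these sets are unions of components.

\emph{The recursion is shallow.} Whp, every split has more than $\tau$ terminals on each side. In Step 3 this follows from Lemmas~\ref{lem:sample} and~\ref{lem:groups}(c). In Step 2, let $X$ be the largest mincut for $(u,v)$. If $X$ has at most $\tau$ terminals, then whp some sample misses it, and so $v\in W$. If its complement has at most $\tau$ terminals, then likewise $u\in W$. Neither is the case. Hence one call makes fewer than $\sigma$ splits.

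The value $j$ never decreases when $U$ shrinks, and it increases after Step 4. So during one call, each vertex belongs to at most $k$ pairs that reach Step 4. Every recursive call receives at most $3g^2\tau$ terminals, which is at most a $1/\sqrt\sigma$ fraction of the terminals of its parent. The recursion therefore has depth at most $d$. Whp every sample in Step 3 has size at most $\sigma$, by a Chernoff bound. Thus Lemma~\ref{lem:model} applies.

\emph{Different components are separated.} We show by induction on $|U|$ that if an admissible cut separates $u,v\in U$, then \textsc{Solve} separates them in $\Pi$. This is clear if $|U|\le\sigma$. Otherwise, follow the pair on the work list that contains both vertices. A split either separates them or keeps them in one pair. In Step 1 we have $j<k$, so the pair is dropped only if it is passed to a recursive call. In Step 4, they are separated or remain on the list, unless both are in $W$.

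In that last case, Lemma~\ref{lem:witness} applies. After possibly reversing the instance and renaming $u$ and $v$, there is an admissible cut $Y$ with $v\in Y$, $u\notin Y$ and $|Y\cap U|\le g\tau$. In each repetition of Step 3, the sample $R$ misses $Y$ with probability at least $1/2$. Suppose it does, and let $j'=\mu(R,v)<k$. The set $X(v)$ contains $q\ge1$ eligible terminals. For the $i$ with $2^{i-1}<q\le2^i$, exactly one of them is a pivot with probability at least $1/(2e)$. So whp, in some repetition, $R$ misses $Y$ and $v$ is in a group. If $u$ is not in this group, then $\Pi$ separates them. Otherwise $Y$ is admissible in the recursive call for the group, and induction applies.

\emph{Running time.} To compute $j$, fix any terminal $z$ and minimize $\mu(z,v)$ and $\mu(v,z)$ over $v\in U$. This suffices because a cut that separates two terminals also separates $z$ from one of them. The pair $u,v$ in Step 2 is found in the same way. A vertex $w\in P$ is in the largest mincut for $(u,v)$ if and only if $\mu(u,\{v,w\})=j$. Hence a call takes $\vol(P)\cdot\Delta\cdot\poly(\sigma)$ time outside its recursive calls.

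One execution of Step 4 peels $O(k\log^2m)$ families. So each vertex of $P$ is in $O(k^2\log^3m)=g^{O(1)}$ pieces of recursive calls, and the total volume of all calls is $m\cdot g^{O(d)}$. We have $\log\sigma=\Theta(\sqrt{\log g\log m})$ and $d=O(\sqrt{\log m/\log g})$. Therefore $g^{O(d)}$, $\poly(\sigma)$ and $\Delta$ are all $2^{O(\log^{3/4}m\,\log^{1/4}g)}$. As $\log g=O(\log k+\log\log m)$, this gives the stated time. There are $\poly(m)$ bad events in total, so a union bound covers all of them.

\emph{The tree.} Run the algorithm for the thresholds $1,\dots,k$. The resulting partitions are nested, so we can order the vertices to make every part of every partition an interval. Join consecutive vertices by an edge whose weight is the largest threshold at which they share a part, or $0$ if there is none. This path is a $k$-partial tree.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
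Let $X$ be the smallest mincut for $(R,v)$, and delete the edges entering $X$. The vertices that can still reach $\Theta\cup\{v\}$ form a subset of $X$ whose entering edges have all been deleted. By minimality, this subset is $X$. So $X$ is determined by $v$ and fewer than $k$ edges, and it belongs to a family of at most $n(m+1)^{k}$ sets that does not depend on $R$. A set with more than $gt$ terminals is missed by $R$ with probability at most $e^{-g/2}$. A union bound finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:groups}]
(a) Give the pivots distinct binary labels of the same length $O(\log n)$, with at least one bit. Let $Z_{h,c}$ be the set of pivots whose $h$th bit is $c$. Every mincut for $(R,v)$ contains $X(v)$. So for an eligible $v$, we have $\mu(R\cup Z_{h,c},v)>j'$ if and only if $Z_{h,c}$ meets $X(v)$. The set $X(v)$ has exactly one pivot if and only if, for every $h$, this happens for exactly one $c$. These values of $c$ then spell out the label of the pivot.

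(b) Let $z$ have a nonempty group, and let its label have bits $z_h$. For each $v$ in the group, $X(v)$ is a mincut for $(R,z)$ that avoids the other pivots. Hence $\mu(R\cup Z_{h,1-z_h},z)=j'$ for every $h$. Let $X_{z,h}$ be the largest mincut for $(R\cup Z_{h,1-z_h},z)$, and let $X_z=\bigcap_hX_{z,h}$. A vertex $w\in P$ is in $X_{z,h}$ if and only if $\mu(R\cup Z_{h,1-z_h},\{z,w\})=j'$, which gives the membership test.

The set $X_z$ is an intersection of mincuts for $(R,z)$, so $\rho(X_z)=j'$. It contains $X(v)$ for every $v$ in the group, and it contains no pivot other than $z$. Suppose it contained a member $v'$ of the group of another pivot $z'$. Then it would be a mincut for $(R,v')$, so it would contain $X(v')\ni z'$, a contradiction.

(c) List the group as $v_1,v_2,\dots$, and let $Y_t=X(v_1)\cup\dots\cup X(v_t)$. This is a union of mincuts for $(R,z)$, so $\rho(Y_t)=j'$. It is therefore the smallest mincut for $(R,\{v_1,\dots,v_t\})$. A vertex $w\in P$ is in $Y_t$ if and only if $\mu(R\cup\{w\},\{v_1,\dots,v_t\})>j'$. Binary search finds the first $t$ for which $Y_t$ has more than $\tau$ terminals. It has at most $\tau+g^2\tau$ terminals, so more than $\tau$ terminals are outside it.
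\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:witness}]
By symmetry, assume that $\mu(R,v)\le j$ for a $\tau$-sample $R$. By Lemma~\ref{lem:sample}, there is an admissible cut $X\ni v$ with $\rho(X)\le j$ and at most $g\tau$ terminals. We are done if $u\notin X$, so assume that $X$ contains both $u$ and $v$. Let $Y$ be an admissible cut that separates them.

If $U\subseteq X\cup Y$, then the complement of $Y$ has at most $g\tau$ terminals. Otherwise $X\cup Y$ separates two terminals, so $\rho(X\cup Y)\ge j\ge\rho(X)$. Submodularity then gives $\rho(X\cap Y)\le\rho(Y)$. Thus $X\cap Y$ is admissible, separates $u$ and $v$, and has at most $g\tau$ terminals.
\end{proof}

\section{Lifting}\label{sec:lift}

This section replaces $G$ by a graph that consists of $D$ copies of it, joined so that all cycles pass through a few hubs at each scale. We call the edges of the new graph \emph{arcs}. The error is controlled by the following quantity.

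\begin{definition}
The \emph{return number} $r(P)$ of $P\subseteq V$ is the least size of an edge set that meets every closed walk visiting both $P$ and $V\setminus P$. Note that $r(P)\le\min\{\rho(P),\rho(V\setminus P)\}$.
\end{definition}

We use the weak expander hierarchy of Jiang, Long, Saranurak and Wang, which is built on the decomposition of Fleischmann, Li and Li~\cite{FLL25}.

\begin{lemma}[Section 3 of~\cite{JLSW25}]\label{lem:hierarchy}
In $m^{1+o(1)}$ time one can compute whp edge sets $E_1,\dots,E_L$ with union $E$, where $L=O(\log m)$, such that the following holds for some $\phi=\Omega(1/\log^4m)$ and every $i$. Consider any multicommodity demand in which each demand pair lies within one SCC of $G-\bigcup_{i'>i}E_{i'}$, and each vertex $v$ sends and receives at most $\deg_{E_i}(v)$ in total. Then this demand can be routed in $G$ with congestion $1/\phi$.
\end{lemma}

\begin{lemma}\label{lem:lift}
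Let $0<\epsilon<1$ and let $s\ge2$ be an integer. Put $T=\lceil2L/(\phi\epsilon)\rceil$, $b=\lceil\log_sn\rceil$ and $D=T^b$. From the hierarchy we can build, in $\tO(mD)$ time, a digraph $\hat G$ whose vertices are $D$ copies of each vertex of $G$ and some \emph{hubs}, with the following properties.
\begin{enumerate}
\item[(a)] The arcs are partitioned into $D$ \emph{lifts} of each edge $(u,v)$. A lift goes from a copy of $u$ to a copy of $v$, either as a single \emph{direct} arc or as two \emph{hub arcs} through a hub. Each copy of $u$ starts exactly one lift of the edge, and each copy of $v$ ends exactly one.
\item[(b)] Each $P\subseteq V$ has an associated set $\hat P$, computable in $\tO(\vol(P)D)$ time, that consists of the copies of $P$ and at most $\vol(P)D$ hubs. The map $P\mapsto\hat P$ preserves inclusion and disjointness, and $\hat V$ is all of $\hat G$. At most $\epsilon D\,r(P)$ hub arcs have exactly one end in $\hat P$.
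\item[(c)] The hubs are divided into tiers $1,\dots,b$. Deleting all hubs leaves an acyclic graph. After deleting the hubs of tiers above $t$, every SCC contains at most $sL$ hubs of tier $t$.
\end{enumerate}
\end{lemma}

The idea is to give each copy a counter that advances on the edges of the hierarchy. A cycle must wrap the counter around, and we send the wrapping copies through a hub. Only a $1/T$ fraction of the copies wrap around, and expansion shows that they barely affect any cut.

\begin{proof}
The \emph{level} of an edge is the largest $i$ with the edge in $E_i$. A \emph{level-$i$ cluster} is an SCC of the subgraph formed by the edges of level at most $i$. The clusters form a laminar family. For a level-$i$ cluster $C$, let $F_C$ be the set of level-$i$ edges with both ends in $C$. If $F_C\ne\emptyset$, the \emph{tier} of $C$ is the $t$ with $s^{t-1}<|C|\le s^t$.

The copies of $v$ are the pairs $(v,x)$ with $x\in\{0,\dots,T-1\}^b$. A cluster $C$ of tier $t$ has one hub of tier $t$ for each value of $(x_{t+1},\dots,x_b)$. An edge $(u,v)$ that is in no $F_C$ lifts to the arcs $(u,x)\to(v,x)$. If $(u,v)\in F_C$ and $C$ has tier $t$, its lifts go from $(u,x)$ to $(v,x')$, where $x'$ is $x$ with $x_t$ increased by one modulo $T$. Such a lift is direct if $x_t<T-1$. Otherwise it passes through the hub of $C$ for $(x_{t+1},\dots,x_b)$. This proves (a).

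For (b), give each $v\in C$ the weight $\deg_{F_C}(v)$. Put the hubs of $C$ in $\hat P$ if $P$ has more than half of the weight of $C$. Let $a_C$ be the smaller of the weights of $C\cap P$ and $C\setminus P$. Exactly $a_CD/T$ arcs at the hubs of $C$ have one end in $\hat P$. The other assertions about $\hat P$ are immediate, so it remains to bound $\sum_Ca_C$.

Fix a level. In each of its clusters $C$, match $a_C$ units of weight in $C\cap P$ with $a_C$ units in $C\setminus P$. Send $1/2$ unit in each direction between matched units. By Lemma~\ref{lem:hierarchy}, all of this can be routed with congestion $1/\phi$. The routes combine into closed walks of total weight $\sum_Ca_C/2$, and each walk visits both $P$ and $V\setminus P$. Hence $\sum_Ca_C\le2r(P)/\phi$ on this level. Summing over the levels gives at most $2L\,r(P)D/(\phi T)\le\epsilon D\,r(P)$ arcs.

For (c), let $0\le t\le b$, and let $G^t$ be $G$ without the sets $F_C$ of tier above $t$. If $i$ is the largest level on a cycle of $G$, then the cycle lies in a level-$i$ cluster $C$ and uses an edge of $F_C$. So every cycle of $G^t$ lies in a cluster with at most $s^t$ vertices. By laminarity, every SCC of $G^t$ has at most $s^t$ vertices. Moreover, every cluster of tier at most $t$ is strongly connected in $G^t$, since its edges of the same or lower level belong only to sets $F_{C'}$ of its own subclusters $C'$.

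Now delete the hubs of tiers above $t$ from $\hat G$. No remaining arc decreases any of the coordinates $x_{t+1},\dots,x_b$, and each remaining lift of an edge outside $G^t$ increases one. So within an SCC these coordinates are constant, and only lifts of edges of $G^t$ occur. Map each copy to its vertex, and each hub to any vertex of its cluster. Each arc of the SCC then corresponds to a walk in $G^t$, so the SCC maps into one SCC of $G^t$. For $t=0$ the latter is a single vertex, which proves acyclicity. For $t\ge1$ it contains at most $s$ clusters of tier $t$ on each level, and each of them has one hub with the given coordinates.
\end{proof}

We write $A^\circ$ for the set of copies of $A\subseteq V$, without any hubs. By (a), a family of $t$ edge-disjoint paths in $G$ lifts to $tD$ arc-disjoint walks. By (b), at most $(1+\epsilon)D\rho(Y)$ arcs enter $\hat Y$. All these properties are preserved when both graphs are reversed.

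\section{Network Codes on the Lift}\label{sec:codes}

We now turn connectivity into rank, following Cheung, Lau and Leung~\cite{CLL13}. Let $\F$ be a prime field whose size is a sufficiently large polynomial in $m$. Give each vertex of $\hat G$ its own $K=2kD$ coordinates. For each arc $a$, choose a uniformly random vector $\alpha_a$ on the coordinates of its head, and another, $\beta_a$, on the coordinates of its tail. Define
\[
N=I-\sum_a\alpha_a\beta_a^{\top},\qquad M=N^{-1}.
\]
We index submatrices by sets of vertices of $\hat G$, rows first. Any fixed principal submatrix of $N$ is invertible whp, by the Schwartz--Zippel lemma, because its determinant has constant term $1$.

\begin{lemma}\label{lem:rank}
Let $S$ be a set of vertices of $\hat G$, with complement $\bar S$.
\begin{enumerate}
\item[(a)] The rank of $M[S,\bar S]$ is at most the number of arcs entering $S$.
\item[(b)] Suppose that $\hat G[S]$ has $t\le K$ arc-disjoint walks from $A$ to $B$. Then whp $N[S,S]^{-1}[B,A]$ has rank at least $t$. If the walks can be extended by distinct arcs $a_1,\dots,a_t$ leaving $S$, then whp the map $f\mapsto(\beta_{a_i}^\top N[S,S]^{-1}f)_{i\le t}$ has rank $t$ on the vectors $f$ supported on $A$.
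\item[(c)] For fixed $A,B\subseteq V$, let $\lambda_k=\min\{k,\lambda(A,B)\}$. Whp,
\[
D\lambda_k\ \le\ \min\{kD,\ \rank M[B^\circ,A^\circ]\}\ \le\ D\lambda_k+\epsilon kD.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The map $y\mapsto Ny$ is a bijection from $\{y:y_S=0,\ (Ny)_S=0\}$ to $\{f:f_S=0,\ (Mf)_S=0\}$. These spaces are the kernels of $N[S,\bar S]$ and $M[S,\bar S]$, so the two blocks have equal rank. The first block is a sum of one matrix of rank at most one for each arc entering $S$.

(b) Shorten the walks to simple paths. For every arc $a$ of the $i$th path, including $a_i$, set $\alpha_a$ and $\beta_a$ to the $i$th unit vector at their vertices. Set all other vectors to zero. Then $N[S,S]$ has determinant $1$, and the relevant matrix contains a $t\times t$ identity. So this minor is a nonzero rational function of degree $\poly(m)$, and the Schwartz--Zippel lemma applies.

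(c) For the lower bound, lift $\lambda_k$ edge-disjoint paths and use (b); the paths are trivial if $A$ meets $B$. For the upper bound, assume $\lambda_k<k$ and apply (a) to $\hat Y$ for a minimum cut $Y$.
\end{proof}

\begin{lemma}\label{lem:solve}
Let $S$ be a fixed set of vertices of $\hat G$. Whp, we can multiply $q$ vectors by $N[S,S]^{-1}$, or by its transpose, in time $(q+1)\poly(K,s,\log m)$ times the number of vertices and arcs of $\hat G[S]$.
\end{lemma}

\begin{proof}
Suppose that $S$ has no hubs of tier above $t$; initially $t=b$. Process the SCCs of $\hat G[S]$ in topological order, moving the contribution of solved variables to the right-hand side. If $t=0$, every SCC is a single vertex and its matrix is the identity.

If $t\ge1$, divide an SCC into its set $S_1$ of hubs of tier $t$ and the rest $S_0$. By Lemma~\ref{lem:lift}(c), $|S_1|\le sL$. Make one recursive call on $S_0$, in which the columns of $N[S_0,S_1]$ are appended to the right-hand sides. This expresses the variables of $S_0$ as affine functions of those of $S_1$. Substitute them into the equations of $S_1$, solve the resulting system of order at most $sLK$, and substitute back.

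There are never more than $q+bsLK$ right-hand sides. The sets at each of the $b+1$ depths of the recursion are disjoint, which gives the time bound. We need only $\poly(m)$ fixed principal submatrices to be invertible. The transpose is handled in the reversed graph.
\end{proof}

\section{Splitting and Peeling}\label{sec:models}

This section proves Lemma~\ref{lem:model}. Put
\[
r_0=d(\sigma+3)k,\qquad \epsilon=\frac1{10\cdot3^d\,r_0},
\]
and build the lift with $s=2^{\lceil\sqrt{\log m\log T}\rceil}$. Then $\log T=O(d+\log(\sigma k\log m))$, and both $\log s$ and $\log D$ are $O(\sqrt{\log m\log T})$. So every polynomial in $d,\sigma,k,s,D$ and $\log m$ is within the bound allowed for $\Delta$. We write $\Delta$ for any such polynomial, and $N_P$ for $N[\hat P,\hat P]$.

\begin{definition}
A \emph{model} of $(P,\Sigma,\Theta)$ with \emph{error} $\eta$ is a matrix $H$ with two properties. Its rows are indexed by $\hat P$ and by extra \emph{sink rows} for $\Theta^\circ$. Its columns are indexed by $\hat P$ and by extra \emph{source columns} for $\Sigma^\circ$.
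\begin{enumerate}
\item $H[\hat P,\hat P]=N_P^{-1}+F_1F_2^\top$, where $F_1$ and $F_2$ have at most $\Delta$ columns. The matrices $F_1,F_2$, the sink rows and the source columns are stored explicitly.
\item For $A,B\subseteq\hat P$, let $H\langle B,A\rangle$ be $H[B,A]$ together with all sink rows and source columns. Then
\begin{equation}\label{eq:model}
\bigl|\,\rank H\langle B,A\rangle-\rank M[B\cup\Theta^\circ,A\cup\Sigma^\circ]\,\bigr|\le\eta D.
\end{equation}
\end{enumerate}
\end{definition}

The matrix $M$ is a model of $(V,\emptyset,\emptyset)$ with error $0$, and $r(V)=0$. We will see that the operations have the following effects.
\begin{itemize}
\item A split keeps the error, adds at most $k$ to the return number of the piece, and adds at most $(k+1)D$ columns to $F_1$ and $F_2$.
\item A peel changes the error from $\eta$ to at most $3\eta+3\epsilon r_0$, adds at most $3k$ to the return number, and adds at most $2kD$ columns to $F_1$ and $F_2$.
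\end{itemize}
So throughout, $r(P)\le r_0$ and $\eta+\epsilon k<1/2$. Also $|\Sigma|+|\Theta|\le d\sigma$. By Lemma~\ref{lem:solve}, multiplying a vector by $H$ or $H^\top$ takes $\vol(P)\Delta$ time. Operations on the reverse of an instance use $H^\top$.

\paragraph{Query.}
Multiply the columns $A^\circ$ and the source columns by a fresh random matrix with $kD$ columns. Reduce the rows $B^\circ$ and the sink rows of the product to a basis. Given $B'$, append the rows of its copies and compute the rank. Whp the result is $\min\{kD,\rank H\langle(B\cup B')^\circ,A^\circ\rangle\}$. By~\eqref{eq:model} and Lemma~\ref{lem:rank}(c), dividing by $D$ and rounding to the nearest integer gives $\mu(A,B\cup B')$.

\paragraph{Restricting a model.}
The other two operations rest on one identity. Let $Q\subseteq P$, let $f$ be a vector on $\hat Q$, and let $y=N_Q^{-1}f$, extended by zeros to $\hat P$. Let $\mathrm{out}(Q)$ be the set of arcs from $\hat Q$ to $\hat P\setminus\hat Q$. Then $N_Py=f-\sum_{a\in\mathrm{out}(Q)}\alpha_a\beta_a^\top y$. Apply $H$, and keep only the rows $\hat Q$ and the sink rows. This gives
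\begin{equation}\label{eq:identity}
Hf=H_0f+\sum_{a\in\mathrm{out}(Q)}(H\alpha_a)\,(\beta_a^\top N_Q^{-1}f),\qquad\text{where}\quad H_0f=HN_PN_Q^{-1}f.
\end{equation}
On the rows $\hat Q$ we have $H_0f=N_Q^{-1}f+F_1(F_2^\top N_PN_Q^{-1})f$. So $H_0$ already has the form required of a model on $Q$, with no new columns in the factors. Its factors and its sink rows are computed by scanning the arcs with tail in $\hat Q$ and making $\Delta$ solves with $N_Q^\top$. For any family of disjoint sets $Q$, this takes $\vol(P)\Delta$ time in total. Each term of the sum in~\eqref{eq:identity} has rank at most one.

\paragraph{Split.}
A closed walk that visits $P\cap X$ and its complement must leave $P$ or use an edge entering $X$. The same is true for $P\setminus X$. So both return numbers are at most $r(P)+k$.

For $Q=P\setminus X$, the set $\mathrm{out}(Q)$ consists of at most $kD$ direct arcs and at most $\epsilon r_0D\le D$ hub arcs. We compute every term of~\eqref{eq:identity} and append it to the factors and the sink rows. The source columns are copied. The resulting model is a submatrix of $H$, so its error is unchanged. The set $P\cap X$ is treated in the same way in the reversed instance.

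\paragraph{Peel.}
Here there are too many pieces to treat one at a time, and $\mathrm{out}(Q)$ can be large. We first choose pieces for which few of these arcs matter. An \emph{exit} of $Q_i$ is an edge from $Q_i$ to $(P\cap X_i)\setminus Q_i$.

\begin{lemma}\label{lem:pieces}
In $\vol(P)\Delta$ time we can find sets $Q_i$ with $U_i\subseteq Q_i\subseteq P\cap X_i$, divided into $O(\log n)$ batches of pairwise disjoint sets, such that the following holds. Each $Q_i$ has at most $2k$ exits, and they are the last edges of edge-disjoint paths that start in $U_i$ and otherwise stay in $Q_i$.
\end{lemma}

\begin{proof}
For $i=1,\dots,p$ in order, let $S_i$ be the set of vertices reachable from $U_i$ within $(P\cap X_i)\setminus(S_1\cup\dots\cup S_{i-1})$. We have $U_i\subseteq S_i$, because $U_i$ avoids the other cuts. These searches make $O(\vol(P))$ membership tests in total.

Let $e_i$ be the value of a maximum flow from $U_i$ to $(P\cap X_i)\setminus S_i$, using the edges with tail in $S_i$ and head in $P\cap X_i$. Each flow path ends in some $S_{i'}\subseteq X_{i'}$ with $i'<i$, and it starts outside $X_{i'}$. So it uses an edge that enters $X_{i'}$ and has its tail in $S_i$. The sets $S_i$ are disjoint, and therefore
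\[
\sum_ie_i\le\sum_i\rho(X_i)<kp.
\]
Hence $e_i\le2k$ for at least half of the indices. We identify them with $O(k)$ augmenting-path searches in each $S_i$. For each such index, let $Q_i\subseteq S_i$ be the source side of a minimum cut in this flow problem. Its exits are exactly the $e_i$ cut edges. Each flow path crosses the cut once, and the initial segments give the required paths. These sets form one batch. We repeat the whole construction from scratch on the remaining indices.
\end{proof}

A closed walk that visits $Q_i$ and its complement must leave $P$, or enter $X_i$, or use an exit. So $r(Q_i)\le r(P)+3k$. The next lemma supplies the models.

\begin{lemma}\label{lem:peel}
For all pieces $Q_i$ of one batch together, models of $(Q_i,\Sigma\cup R,\Theta)$ with error at most $3\eta+3\epsilon r_0$ can be built in $\vol(P)\Delta$ time.
\end{lemma}

\begin{proof}
Fix a piece, and write $Q,U,X$ for $Q_i,U_i,X_i$. All outputs of $H$ below are restricted to the rows $\hat Q$ and the sink rows. The source columns of the new model are the old source columns together with the columns $R^\circ$ of $H$. Let $\mathcal S_0$ be their span.

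\emph{The outside contributes almost nothing beyond $\mathcal S_0$.} Let $\mathcal S$ be spanned by the old source columns, the columns $\hat P\setminus\hat X$, and the vectors $H\alpha_a$ for the hub arcs $a\in\mathrm{out}(Q)$. It contains $\mathcal S_0$, because $X$ avoids $R$. The set $\hat X$ contains $\hat Q\cup\Theta^\circ$ and avoids $\Sigma^\circ$. So by~\eqref{eq:model}, Lemma~\ref{lem:rank}(a) and Lemma~\ref{lem:lift}(b),
\[
\dim\mathcal S\le(1+\epsilon)jD+\eta D+\epsilon r_0D.
\]
The set $Q$ contains a vertex $v$ with $\mu(R,v)=j$. So~\eqref{eq:model} and Lemma~\ref{lem:rank}(c) give $\dim\mathcal S_0\ge jD-\eta D$. Hence
\begin{equation}\label{eq:gap}
\dim\mathcal S-\dim\mathcal S_0\le(2\eta+2\epsilon r_0)D.
\end{equation}

Let $a_1,\dots,a_e$ be the direct lifts of the exits of $Q$, so $e\le2kD$. Every other arc of $\mathrm{out}(Q)$ is a hub arc or has its head outside $\hat X$. Let $\Psi f=(\beta_{a_h}^\top N_Q^{-1}f)_{h\le e}$, and let $\Gamma^*$ be the matrix with columns $H\alpha_{a_h}$. Then~\eqref{eq:identity} becomes
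\begin{equation}\label{eq:mod}
Hf\equiv H_0f+\Gamma^*\Psi f\pmod{\mathcal S}.
\end{equation}
We can compute $\Psi$ by $e$ solves with $N_Q^\top$. It remains to learn $\Gamma^*$ modulo $\mathcal S$.

\emph{Inputs at $U$ control almost all exit arcs.} Lift the paths of Lemma~\ref{lem:pieces}. This gives between $e$ and $K$ arc-disjoint walks from $U^\circ$. Discard those that use a hub arc with exactly one end in $\hat Q$; there are at most $\epsilon r_0D$ of them. Each remaining walk stays in $\hat Q$ until its last arc, which is one of the $a_h$. By Lemma~\ref{lem:rank}(b), the rank $t$ of $\Psi$ on the vectors supported on $U^\circ$ satisfies $t\ge e-\epsilon r_0D$. Choose unit vectors $f_1,\dots,f_t$ on $U^\circ$ such that $\Psi f_1,\dots,\Psi f_t$ are independent.

\emph{All pieces can be measured together.} For each $h\le K$, add up the vectors $f_h$ of all pieces in the batch, taking zero where $h>t$. Multiply the sum by $H$. This takes $K$ multiplications for the entire batch. The inputs of the other pieces are supported on copies of sets $U_{i'}$, which lie outside $\hat X$. So their contribution lies in $\mathcal S$. After subtracting $H_0f_h$, we obtain by~\eqref{eq:mod} a vector
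\[
y_h\equiv\Gamma^*\Psi f_h\pmod{\mathcal S}.
\]
Choose any matrix $\Gamma$ with $\Gamma\Psi f_h=y_h$ for all $h\le t$. The new model $H'$ is $H_0+\Gamma\Psi$, together with the new source columns. It has the required form, with at most $2kD$ more columns in its factors.

\emph{The error.} Modulo $\mathcal S$, the matrix $\Gamma^*-\Gamma$ vanishes on a $t$-dimensional subspace of $\F^e$. So its image has dimension at most $e-t\le\epsilon r_0D$ modulo $\mathcal S$. By~\eqref{eq:mod} and~\eqref{eq:gap}, there is a space $\mathcal S^+\supseteq\mathcal S_0$ with
\[
\dim\mathcal S^+-\dim\mathcal S_0\le(2\eta+3\epsilon r_0)D
\]
that contains the difference between each column of $H'$ and the corresponding column of $H$.

Now take any $A,B\subseteq\hat Q$. The column spaces of $H'\langle B,A\rangle$ and $H\langle B,A\cup R^\circ\rangle$ both contain the restriction of $\mathcal S_0$ to their rows. They become equal when the restriction of $\mathcal S^+$ is added to them. So their dimensions differ by at most $(2\eta+3\epsilon r_0)D$. Combining this with~\eqref{eq:model} for $H$ proves~\eqref{eq:model} for $H'$, with error $3\eta+3\epsilon r_0$.
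\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:model}]
The three operations are described above, and it remains to address adaptivity. Fix the hierarchy and the random choices of the calling algorithm, and consider the run in which every query is answered correctly. Its pieces, cuts and queries do not depend on the code or on the random matrices used by Query. This run relies on $\poly(m)$ events of three kinds: a fixed principal submatrix of $N$ is invertible, a fixed application of Lemma~\ref{lem:rank} succeeds, and a multiplication by a fresh random matrix preserves a rank up to $kD$. Since $\F$ is a large enough polynomial, whp they all hold. By induction on the operations, the actual run then coincides with this one.
\end{proof}

\section{Large Cut Values}

Few vertices can take part in large cut values, so these values can be handled by maxflows.

\begin{proof}[Proof of Theorem~\ref{thm:full}]
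Fix $\gamma\in(0,1/2)$ small enough that Theorem~\ref{thm:main} takes $O(m^{3/2})$ time for $k=\lceil m^\gamma\rceil$, and compute the $k$-partial tree. Each $k$-edge-connected component is a subpath of this tree, and it suffices to replace that subpath by a tree of the exact values on the component. Every vertex in a component of size at least two has in-degree at least $k$, so there are at most $m/k$ such vertices.

For a vertex set $S$ and a threshold $t$, we can find the classes of the relation $\bar\lambda\ge t$ on $S$ with $O(|S|-1)$ maxflows. Start with $S$ as a single part. While some part has two vertices, compute both minimum cuts between them. If one has value less than $t$, split the part along it. Otherwise merge the two vertices into one representative. Each of the two outcomes occurs fewer than $|S|$ times.

Suppose all values on $S$ are known to lie in $[a,b]$; initially this interval is $[k,m]$. If $a=b$, any tree with weights $a$ will do. Otherwise find the classes for $t=\lceil(a+b)/2\rceil$. Recurse on each class with the interval $[t,b]$, and on a set of class representatives with the interval $[a,t-1]$. The union of the resulting trees is correct, because a value below $t$ depends only on the classes of its two vertices. The sum of $|S|-1$ over the subproblems is preserved, and the depth is $O(\log m)$. So we use $O((m/k)\log m)$ maxflows. With the algorithm of~\cite{CKLPPS22}, they take $m^{2-\gamma+o(1)}$ time.
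\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Under SETH, no $O(N^{2-\delta'})$-time algorithm with $\delta'>0$ decides whether two sets $A,B$ of $N$ Boolean vectors of polylogarithmic dimension contain an orthogonal pair~\cite{Williams05}. Divide $A$ into $O(N^{1-\gamma})$ blocks of size at most $N^\gamma$.

For a block $A'$ of size $k$, build a graph with a vertex $s$ and with one vertex for each vector of $A'$, each coordinate, and each vector of $B$. Add unit-capacity edges $s\to a$ for $a\in A'$, and $a\to i$ whenever $a_i=1$. Add edges of capacity $k$ from $i$ to $b$ whenever $b_i=1$, and from each $b\in B$ to $s$. Then $\lambda(b,s)\ge k$, and $\lambda(s,b)$ is the number of vectors of $A'$ that are not orthogonal to $b$. So the block contains no vector orthogonal to $b$ if and only if $b$ and $s$ are in the same $k$-edge-connected component.

The graph has $m$ edges with $N\le m\le\tO(N)$. Running the supposed algorithm on all blocks, with $O(\log N)$ repetitions each, would decide the instance in $\tO(N^{2-\delta})$ time.
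\end{proof}

\begin{thebibliography}{GKK$^+$26}
\small

\bibitem[AKT21]{AKT21} A.~Abboud, R.~Krauthgamer and O.~Trabelsi. Subcubic algorithms for Gomory--Hu tree in unweighted graphs. STOC 2021.

\bibitem[ALPS23]{ALPS23} A.~Abboud, J.~Li, D.~Panigrahi and T.~Saranurak. All-pairs max-flow is no harder than single-pair max-flow: Gomory--Hu trees in almost-linear time. FOCS 2023.

\bibitem[BBL$^+$25]{BBLST25} A.~Bernstein, J.~Blikstad, J.~Li, T.~Saranurak and T.-W.~Tu. Combinatorial maximum flow via weighted push-relabel on shortcut graphs. FOCS 2025.

\bibitem[Ben95]{Benczur95} A.~A.~Bencz\'ur. Counterexamples for directed and node capacitated cut-trees. \emph{SIAM J. Comput.}, 1995.

\bibitem[CKL$^+$22]{CKLPPS22} L.~Chen, R.~Kyng, Y.~P.~Liu, R.~Peng, M.~Probst Gutenberg and S.~Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. FOCS 2022.

\bibitem[CLL13]{CLL13} H.~Y.~Cheung, L.~C.~Lau and K.~M.~Leung. Graph connectivities, network coding, and expander graphs. \emph{SIAM J. Comput.}, 2013.

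\bibitem[CLN$^+$21]{CLNPS21} R.~Cen, J.~Li, D.~Nanongkai, D.~Panigrahi and T.~Saranurak. Minimum cuts in directed graphs via $\sqrt n$ max-flows. arXiv:2104.07898, 2021.

\bibitem[FLL25]{FLL25} H.~Fleischmann, G.~Z.~Li and J.~Li. Improved directed expander decompositions. arXiv:2507.09729, 2025.

\bibitem[FLSW26]{FLSW26} H.~Fleischmann, J.~Li, T.~Saranurak and B.~Wang. Directed global minimum cut in almost-linear time. arXiv:2610.10898, 2026.

\bibitem[GIK24]{GIK24} L.~Georgiadis, G.~F.~Italiano and E.~Kosinas. Computing the 3-edge-connected components of directed graphs in linear time. FOCS 2024.

\bibitem[GILP15]{GILP15} L.~Georgiadis, G.~F.~Italiano, L.~Laura and N.~Parotsidis. 2-edge connectivity in directed graphs. SODA 2015.

\bibitem[GKK$^+$26]{GKKPP26} L.~Georgiadis, E.~Kipouridis, E.~Kosinas, C.~Papadopoulos and N.~Parotsidis. Computing the $(k+2)$-edge-connected components in $k$-edge-connected digraphs in subquadratic time. arXiv:2604.27474, 2026.

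\bibitem[HJS26]{HJS26} B.~Haeupler, Y.~Jiang and T.~Saranurak. DAG projections: reducing distance and flow problems to DAGs. arXiv:2604.04752, 2026.

\bibitem[HKP07]{HKP07} R.~Hariharan, T.~Kavitha and D.~Panigrahi. Efficient algorithms for computing all low $s$-$t$ edge connectivities and related problems. SODA 2007.

\bibitem[JLSW25]{JLSW25} Y.~Jiang, Y.~Long, T.~Saranurak and B.~Wang. Approximating directed minimum cut and arborescence packing via directed expander hierarchies. arXiv:2512.05300, 2025.

\bibitem[KT18]{KT18} R.~Krauthgamer and O.~Trabelsi. Conditional lower bounds for all-pairs max-flow. \emph{ACM Trans. Algorithms}, 2018.

\bibitem[LLY11]{LLY11} L.~Lin, J.~Lu and L.~Ying. Fast construction of hierarchical matrix representation from matrix--vector multiplication. \emph{J. Comput. Phys.}, 2011.

\bibitem[LP20]{LP20} J.~Li and D.~Panigrahi. Deterministic min-cut in poly-logarithmic max-flows. FOCS 2020.

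\bibitem[NW93]{NW93} H.~Nagamochi and T.~Watanabe. Computing $k$-edge-connected components of a multigraph. \emph{IEICE Trans. Fundamentals}, 1993.

\bibitem[Sch79]{Schnorr79} C.-P.~Schnorr. Bottlenecks and edge connectivity in unsymmetrical networks. \emph{SIAM J. Comput.}, 1979.

\bibitem[Tar72]{Tarjan72} R.~E.~Tarjan. Depth-first search and linear graph algorithms. \emph{SIAM J. Comput.}, 1972.

\bibitem[Wil05]{Williams05} R.~Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. \emph{Theoret. Comput. Sci.}, 2005.

\end{thebibliography}

\end{document}
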